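\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rd}[1]{\lfloor #1\rfloor_\delta}
\newcommand{\eps}{\epsilon}

\title{Below Distortion $2k-1$:\\ Sharp Dimension Bounds for Piecewise Embeddings into Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Johnson and Lindenstrauss asked for the smallest dimension of a normed space, which may depend on the metric, into which an $n$-point metric embeds with distortion $D$. For fixed $D$, the best upper bound has been Matou\v{s}ek's 1996 embedding into $\ell_\infty$, with distortion $2k-1$ and dimension $O(k\cdot n^{1/k}\log n)$.

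We show that a suitable norm halves this distortion, once the metric is cut into a constant number of pieces. For every non-integer $D>1$, every $n$-point metric can be partitioned into $O_D(1)$ pieces, each of which embeds with distortion $D$ into a normed space of dimension $O_D(n^{1/\lfloor D\rfloor}\log^2 n)$. One piece suffices when the size of a ball depends only on its radius, as in vertex-transitive graphs. The exponent $1/\lfloor D\rfloor$ is optimal, even for embedding a constant fraction of the points of a vertex-transitive metric. The lower bound does not rely on the girth conjecture.

For an arbitrary metric in one piece, we obtain distortion $2k-2+\eps$ with dimension $O_{k,\eps}(n^{1/k}\log^2 n)$, for every $k\ge2$. This answers the question of Johnson and Lindenstrauss, up to logarithmic factors, for $2<D<3$: the dimension is about $\sqrt n$, whereas $\ell_\infty$ requires $\Omega(n)$. For larger $D$ the one-piece question remains open.
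\end{abstract}

\section{Introduction}

A map $\Phi$ from a metric space $(X,d)$ to a normed space has {\em distortion} at most $D$ if, after rescaling,
\[
d(x,y)/D\le\|\Phi(x)-\Phi(y)\|\le d(x,y)\qquad\text{for all }x,y\in X.
\]
Let $\dim_D(X)$ be the least dimension of a normed space that admits such a map, and let $\dim_D(n)$ be the maximum of $\dim_D(X)$ over all $n$-point metrics. The norm is allowed to depend on $X$.

The problem of estimating $\dim_D(n)$ was posed by Johnson and Lindenstrauss \cite{JL84}, in the paper that contains their dimension reduction lemma. It was studied in \cite{Bou85,JLS87,AR92,Mat92,LLR95,Mat96,Nao17,Nao21}, and it is a main theme of Naor's survey \cite{Nao18}. Sharp bounds for superlogarithmic distortion were obtained by Altschuler and Tikhomirov \cite{AT25}. Here we consider fixed $D$, where the dimension is polynomial in $n$ and the question is to find the exponent.

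For $D<2$, Arias-de-Reyna and Rodr\'iguez-Piazza \cite{AR92} proved that $\dim_D(n)$ is linear in $n$. For larger $D$, Matou\v{s}ek \cite{Mat96} proved a lower bound with exponent about $1/(2D)$, and an upper bound with exponent about $2/D$. Specifically, for every integer $k\ge1$ he embedded any $n$-point metric into $\ell_\infty$ with distortion $2k-1$ and dimension $O(k\cdot n^{1/k}\log n)$. As Elkin and Neiman \cite{EN19} stress in their work on prioritized versions of this embedding, the leading constant in the distortion matters: losing a factor of 2 there amounts to squaring the dimension.

The value $2k-1$ is the familiar barrier of spanners and distance oracles \cite{TZ05}. Matou\v{s}ek showed that it is also a barrier for any single normed space that must host all $n$-point metrics. For such spaces his exponent is optimal when $D\in[1,7)\cup[9,11)$, and for all $D$ under the Erd\H{o}s girth conjecture. That argument counts metrics, so it does not apply when the norm is chosen after the metric. However, to the best of our knowledge, this freedom was not known to improve the exponent for any $D$.

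Our main result is that it halves the distortion, provided that the metric may be cut into a number of pieces that is independent of $n$. We show that every $n$-point metric can be partitioned into $(k/\eps)^{O(k)}$ pieces $Y$, each satisfying
\begin{equation}\label{eq:main}
\dim_{k+\eps}(Y)\le (k/\eps)^{O(1)}\cdot n^{1/k}\log^2 n
\end{equation}
(Theorem~\ref{thm:pieces}). For a given large distortion, this is roughly the square root of Matou\v{s}ek's dimension. Call a metric {\em homogeneous} if the number of points in a ball depends only on its radius. Every vertex-transitive graph, weighted or not, gives such a metric. For homogeneous metrics the partition is trivial, and \eqref{eq:main} holds for the entire space.

Our second result is that this tradeoff is the right one. For every $k$ and $\alpha>0$ we exhibit homogeneous metrics in which every set of $\alpha n$ points needs dimension $\Omega(n^{1/k})$, in any norm, for any fixed distortion below $k+1$ (Theorem~\ref{thm:lower}). Hence for every non-integer $D>1$ the exponent is exactly $1/\lfloor D\rfloor$ in three settings: for homogeneous metrics, for partitions of arbitrary metrics into $O_D(1)$ pieces, and for subsets of size $\Omega_D(n)$ of arbitrary metrics. For comparison, the lower bound of \cite{Mat96} starts from a graph of girth larger than $2D$, and improves with the density of that graph. To reach the exponent $1/\lfloor D\rfloor$ it needs graphs that meet the girth conjecture. These are known for $\lfloor D\rfloor\in\{1,2,3,5\}$, and for these values we claim no novelty for the resulting bound on $\dim_D(n)$.

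Our third result is for an arbitrary metric in one piece. For every $k\ge 2$ we achieve distortion $2k-2+\eps$ with the dimension in \eqref{eq:main} (Theorem~\ref{thm:whole}). This lowers Matou\v{s}ek's exponent from $1/(k-1)$ to $1/k$ for all $2k-2<D<2k-1$. In particular,
\[
\Omega_D(\sqrt n)\le \dim_D(n)\le O_D(\sqrt n\cdot\log^2n)\qquad\text{for }2<D<3 .
\]
This appears to be the first range beyond $D<2$ in which the exponent of $\dim_D(n)$ is determined. In this range $\ell_\infty$ requires dimension $\Omega_D(n)$ \cite{Mat96}.

We do not settle the one-piece problem in general. For non-integer $D>3$ our bounds place the exponent of $\dim_D(n)$ between $1/\lfloor D\rfloor$ and $1/(\lfloor D/2\rfloor+1)$. We also do not determine the exponents at the integers $D\ge 2$.

\subsection{Technical Overview}

\paragraph{Choosing the norm.}
An embedding into $\ell_\infty$ is a list of 1-Lipschitz functions, such that every pair of points is separated well by one of them. Each function costs a coordinate, so it must serve many pairs. We give every pair its own function, which is a difference of two members of a fixed family $\cF$. The family may be large, but only about $n^{1/k}$ of its members are nonzero at any given point. A random projection of $\R^{\cF}$ to about $n^{1/k}$ dimensions then preserves all these functions, up to an error with a small Lipschitz constant. The projected functionals define the norm. This is the standard way to bound the approximate rank of a matrix (see, e.g., \cite{ALSV13}), applied here to difference quotients.

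\paragraph{Two bumps instead of one.}
The members of $\cF$ are essentially the {\em bumps} $z\mapsto\max\{R-d(z,a),0\}$. Their centers come from a hierarchy of random landmarks, in the style of Thorup and Zwick \cite{TZ05}. For a pair $x,y$ we subtract a bump near $y$ from a bump near $x$. If the centers are far enough apart, the heights add up while the Lipschitz constant stays 1. This is the source of the factor 2. To find two bumps that are both tall and far apart, we take them from possibly different levels of the hierarchy, scanning the radii upwards around $x$ and downwards around $y$.

The pieces are needed in our argument because a point in a dense region may lie under too many bumps that belong to sparser regions. Letting the radius $R$ vary with $z$ would restore sparsity, but would double the Lipschitz constant. Instead, we group together points whose balls grow either at nearly the same radii or at very different ones.

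\paragraph{Embedding in one piece.}
The lowest level of bumps can be made sparse without any partition. It handles the pairs that are far from a set of about $n^{1-1/k}$ landmarks. For the other pairs we use Matou\v{s}ek's chain of balls. As in the prioritized embedding of Elkin and Neiman \cite{EN19}, the chain is shorter when its first ball is already heavy. The landmarks play the role of their high-priority points.

\paragraph{The lower bound.}
We replace graphs of high girth by Cayley graphs of binary BCH codes, whose use as explicit pseudorandom graphs is classical (see, e.g., \cite{Alo94}). They have many short cycles, but each short cycle uses every generator an even number of times. Consequently they have covers in which points of a common fiber are at distance at least $2k+2$. Following the idea behind \cite{AR92,Mat96}, distortion below $k+1$ forces the neighborhoods of two such points to be separated. In place of the sign-pattern counting of \cite{Mat96}, we use an eigenvalue bound to show that the barycenters of these neighborhoods nearly coincide in low dimension. John's theorem was combined with a spectral gap already in \cite{LLR95}.

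\section{From Sparse Families of Functions to Norms}

Throughout, $(X,d)$ has $n\ge2$ points. We write $B(x,r)$ and $B^o(x,r)$ for the closed and open balls in $X$, and $u_+=\max\{u,0\}$. Fix a parameter $0<\delta\le1/10$. We will use the following estimate: if $K\ge1$, $0<\eps\le1$ and $\delta=\eps/(10K^2)$, then
\begin{equation}\label{eq:delta}
\frac{1+\delta}{1/K-4\delta}=K\left(1+\frac{(1+4K)\delta}{1-4K\delta}\right)\le K(1+10K\delta)=K+\eps .
\end{equation}

\subsection{Compression}

We use the Johnson--Lindenstrauss lemma \cite{JL84} in its inner product form. For any $N\ge2$ vectors in the Euclidean unit ball and any $0<\gamma<1$, there is a linear map $\Pi$ into $\R^{O(\gamma^{-2}\log N)}$ such that $|\langle\Pi u,\Pi w\rangle-\langle u,w\rangle|\le\gamma$ for any two of the vectors. (Apply the usual form to all the vectors $u\pm w$.)

\begin{lemma}\label{lem:compress}
Let $Y\subseteq X$ and $\Lambda\ge1$. Let $\cF$ be a family of real functions on $Y$ such that
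\begin{equation}\label{eq:energy}
\sum_{f\in\cF}(f(z)-f(z'))^2\le\Lambda\cdot d(z,z')^2\qquad\text{for all }z,z'\in Y.
\end{equation}
Let $\cG$ be a set of at most $n^2$ functions, each of the form $f-f'$ with $f,f'\in\cF\cup\{0\}$. Then there is a map $\Phi$ from $Y$ to a normed space of dimension $O(\Lambda\delta^{-2}\log n)$ such that for all $z,z'\in Y$,
\[
\Big|\,\|\Phi(z)-\Phi(z')\|-\max_{g\in\cG}|g(z)-g(z')|\,\Big|\le\delta\cdot d(z,z') .
\]
(The maximum over an empty set is 0.)
\end{lemma}
\begin{proof}
Discard the members of $\cF$ that are not used by $\cG$, so that $\cF$ is finite, and let $F(z)=(f(z))_{f\in\cF}$. Every $g\in\cG$ can be written as $g(z)=\langle w_g,F(z)\rangle$ with $\|w_g\|_2\le2$. By \eqref{eq:energy}, the vectors
\[
\frac{w_g}2\quad(g\in\cG)\qquad\text{and}\qquad\frac{F(z)-F(z')}{\sqrt\Lambda\cdot d(z,z')}\quad(z\ne z'\in Y)
\]
lie in the unit ball, and there are at most $2n^2$ of them. Let $\Pi$ be the map given by the Johnson--Lindenstrauss lemma for these vectors, with $\gamma=\delta/(2\sqrt\Lambda)$, and put $\Phi=\Pi F$. For all $g,z,z'$ we get
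\[
\big|\langle\Pi w_g,\Phi(z)-\Phi(z')\rangle-(g(z)-g(z'))\big|\le\delta\cdot d(z,z') .
\]
So the seminorm $\|v\|=\max_{g\in\cG}|\langle\Pi w_g,v\rangle|$ satisfies the conclusion. Taking the quotient by its kernel turns it into a norm, and does not increase the dimension.
\end{proof}

\subsection{Bumps}

Let $\cR$ be the set of integer powers of $1+\delta$. For $T>0$ let $\rd T$ be the largest element of $\cR$ that is at most $T$, and let $\rd0=0$. Put
\[
p=\left\lceil\log_{1+\delta}(1/\delta)\right\rceil ,
\]
so that $2/\delta\le p=O(\delta^{-1}\log(1/\delta))$. For $R\in\cR\cup\{0\}$ and $u\ge0$ define
\[
\varphi_R(u)=\min\{(R-u)_+,\ (1-2\delta)R\}.
\]
This function is non-increasing and 1-Lipschitz. Its flat top is what keeps our bounds independent of the aspect ratio of $X$.

\begin{claim}\label{claim:profile}
The following hold.
\begin{enumerate}
\item For all $u,u'\ge0$, $\sum_{R\in\cR}(\varphi_R(u)-\varphi_R(u'))^2\le p\cdot(u-u')^2$.
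\item For all $T,u\ge0$, $\varphi_{\rd T}(u)\ge(1-3\delta)T-u$.
\end{enumerate}
\end{claim}
\begin{proof}
The function $\varphi_R$ has slope $-1$ on $(2\delta R,R)$, and is constant on each side of this interval. Any number lies in at most $p$ of these intervals, so $\sum_R|\varphi_R(u)-\varphi_R(u')|\le p|u-u'|$. Each term is at most $|u-u'|$, which gives the first item. The second follows from $\varphi_R(u)\ge(1-2\delta)R-u$ and $\rd T\ge(1-\delta)T$.
\end{proof}

\begin{claim}\label{claim:two}
Let $a,a'\in X$ and $T,T'\ge0$ satisfy $T+T'\le d(a,a')$. Let $f,f'$ be 1-Lipschitz functions on $Y\subseteq X$, with $0\le f(z)\le(T-d(z,a))_+$ and $0\le f'(z)\le(T'-d(z,a'))_+$ for all $z\in Y$. Then $f-f'$ is 1-Lipschitz.
\end{claim}
\begin{proof}
By the triangle inequality, $f$ and $f'$ are never positive at the same point. Fix $z,z'\in Y$. If one of the two functions vanishes at both points, there is nothing to prove. Otherwise we may assume that $f(z)>0$ and $f'(z')>0$, so $f'(z)=f(z')=0$. The values of $f-f'$ at the two points then differ by
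\[
f(z)+f'(z')\le d(a,a')-d(z,a)-d(z',a')\le d(z,z').\qedhere
\]
\end{proof}

\section{Piecewise Embedding of Arbitrary Metrics}\label{sec:pieces}

\subsection{Balancing the Radii}

The next lemma selects the levels of the two bumps. Its first inequality will keep them apart, and its second will make them tall enough.

\begin{lemma}\label{lem:balance}
Let $k\ge1$ be an integer and $\tau>0$. Let $0=u_0\le\dots\le u_{k-1}<u_k=\infty$ and $0=v_0\le\dots\le v_{k-1}<v_k=\infty$. Then there are $0\le i,j\le k-1$ such that
\[
u_i+v_j\le\frac{(k-1)\tau}2\qquad\text{and}\qquad(u_{i+1}-u_i)+(v_{j+1}-v_j)\ge\tau .
\]
\end{lemma}
\begin{proof}
Let $U=(k-1)\tau/2$. If $u_{k-1}\le U$ take $(i,j)=(k-1,0)$, and if $v_{k-1}\le U$ take $(0,k-1)$. This covers $k=1$.

Otherwise, each $t\in[0,U]$ lies in exactly one of the intervals $[u_i,u_{i+1})$ with $i\le k-2$. Let $\ell(t)$ be the length of this interval, and define $\ell'(t)$ in the same way from the $v_j$. Each of the $k-1$ intervals contributes at most 1 to $\int_0^Udt/\ell(t)$, and likewise for $\ell'$. Therefore
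\[
\int_0^U\left(\frac1{\ell(t)}+\frac1{\ell'(U-t)}\right)dt\le2(k-1)=U\cdot\frac4\tau .
\]
Pick $t$ for which the integrand is at most $4/\tau$. The inequality between the arithmetic and harmonic means gives $\ell(t)+\ell'(U-t)\ge\tau$. The left endpoints of the two corresponding intervals are at most $t$ and $U-t$, so their sum is at most $U$.
\end{proof}

\subsection{The Embedding}

Let $k\ge1$ be an integer, let $0<\eps\le1/2$, and set $\delta=\eps/(10k^2)$. We may assume that $k\le\lceil\log_2n\rceil\le n$, since the result for $k=\lceil\log_2n\rceil$ implies it for larger $k$.

For $0\le i\le k-1$ let $r_i(x)$ be the least $r\ge 0$ with $|B(x,r)|\ge n^{i/k}$, and let $r_k(x)=\infty$. Then $r_0=0$, the functions $r_1,\dots,r_{k-1}$ are positive and 1-Lipschitz, and $|B^o(x,r_{i+1}(x))|\le n^{(i+1)/k}$ for all $0\le i\le k-1$.

\begin{claim}\label{claim:landmarks}
There are sets $A_0,\dots,A_{k-1}\subseteq X$ such that for all $x\in X$ and $0\le i\le k-1$,
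\[
A_i\cap B(x,r_i(x))\ne\emptyset\qquad\text{and}\qquad|A_i\cap B^o(x,r_{i+1}(x))|\le24n^{1/k}\ln n .
\]
\end{claim}
\begin{proof}
Put each point in $A_i$ independently with probability $\min\{1,4n^{-i/k}\ln n\}$. For fixed $x$ and $i$, the first condition fails with probability at most $n^{-4}$. The count in the second condition has mean at most $\mu=4n^{1/k}\ln n$. By the Chernoff bound it exceeds $6\mu$ with probability at most $2^{-6\mu}\le n^{-4}$. The total failure probability is at most $2kn^{-3}<1$.
\end{proof}

Fix such sets. The {\em bunch} of $z\in X$ is the set of pairs $(i,a)$ with $a\in A_i$ and $d(z,a)<r_{i+1}(z)$. Every bunch has size at most $b=24kn^{1/k}\ln n$.

\paragraph{Construction.}
For $1\le i\le k-1$ write $\rho_i(x)=\rd{r_i(x)}=(1+\delta)^{e_i(x)}$, and let $\rho_k(x)=\infty$. Give $x$ the color
\[
\big(e_1(x)\bmod p,\ \dots,\ e_{k-1}(x)\bmod p\big).
\]
The pieces are the color classes, so there are at most $p^{k-1}$ of them. If $X$ is homogeneous, then every $r_i$ is constant and there is only one piece.

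Fix a piece $Y$. The family $\cF$ has a function on $Y$ for each $0\le i\le k-1$, $a\in A_i$ and $R\in\cR$, namely
\[
f_{i,a,R}(z)=\begin{cases}\varphi_R(d(z,a))&\text{if }R\le\rho_{i+1}(z),\\0&\text{otherwise.}\end{cases}
\]
The center $a$ need not belong to $Y$. We also write $f_{i,a,0}=0$.

\begin{claim}\label{claim:family}
Every function in $\cF$ is 1-Lipschitz on $Y$, and \eqref{eq:energy} holds with $\Lambda=4bp$.
\end{claim}
\begin{proof}
Fix $z,z'\in Y$ and a pair $(i,a)$. Let $\rho=\rho_{i+1}(z)$ and $\rho'=\rho_{i+1}(z')$, and assume without loss of generality that $\rho'\le\rho$. We bound the difference $|f_{i,a,R}(z)-f_{i,a,R}(z')|$ in three ranges of $R$.

For $R>\rho$ the difference is zero.

For $R\le\rho'$ it equals $|\varphi_R(d(z,a))-\varphi_R(d(z',a))|$, which is at most $d(z,z')$. By Claim~\ref{claim:profile}, the squares of these differences sum to at most $p\cdot d(z,z')^2$.

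The range $\rho'<R\le\rho$ is nonempty only if $\rho'<\rho$, in which case both are finite. Since $z$ and $z'$ have the same color, $\rho'\le(1+\delta)^{-p}\rho\le\delta\rho$. As $r_{i+1}$ is 1-Lipschitz,
\[
d(z,z')\ge r_{i+1}(z)-r_{i+1}(z')\ge\rho-(1+\delta)\rho'\ge(1-2\delta)\rho .
\]
In this range the difference is therefore at most $(1-2\delta)R\le(R/\rho)\cdot d(z,z')\le d(z,z')$. The squares sum to at most $d(z,z')^2\sum_{t\ge0}(1+\delta)^{-2t}\le p\cdot d(z,z')^2$.

This proves the Lipschitz bound, and shows that $(i,a)$ contributes at most $2p\cdot d(z,z')^2$ to \eqref{eq:energy}. Finally, $f_{i,a,R}(z)\ne0$ implies $d(z,a)<R\le r_{i+1}(z)$. So only the at most $2b$ pairs in the bunches of $z$ and $z'$ contribute.
\end{proof}

\paragraph{Distortion bound.}
Fix distinct $x,y\in Y$, and let $\Delta=d(x,y)$ and $\tau=\Delta/k$. Apply Lemma~\ref{lem:balance} to the sequences $r_0(x),\dots,r_k(x)$ and $r_0(y),\dots,r_k(y)$, and let $i,j$ be the resulting indices. Write $u=r_i(x)$ and $v=r_j(y)$. By the second inequality of the lemma, we can choose $T,T'$ with
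\[
u\le T\le r_{i+1}(x),\qquad v\le T'\le r_{j+1}(y),\qquad(T-u)+(T'-v)=\tau .
\]
By Claim~\ref{claim:landmarks} there are $a\in A_i$ and $a'\in A_j$ with $d(x,a)\le u$ and $d(y,a')\le v$. The first inequality of the lemma says that $2(u+v)+\tau\le\Delta$, so
\begin{equation}\label{eq:apart}
T+T'=u+v+\tau\le\Delta-u-v\le d(a,a') .
\end{equation}
Let $f=f_{i,a,\rd T}$ and $f'=f_{j,a',\rd{T'}}$, and define $g_{xy}=f-f'$. By \eqref{eq:apart} and Claims~\ref{claim:two} and~\ref{claim:family}, the function $g_{xy}$ is 1-Lipschitz on $Y$.

We now evaluate it at $x$ and $y$. By \eqref{eq:apart}, $d(y,a)\ge\Delta-u\ge T$, so $f(y)=0$. Since $T\le r_{i+1}(x)$, we have $\rd T\le\rho_{i+1}(x)$, and Claim~\ref{claim:profile} gives
\[
f(x)=\varphi_{\rd T}(d(x,a))\ge(1-3\delta)T-u .
\]
Symmetrically, $f'(x)=0$ and $f'(y)\ge(1-3\delta)T'-v$. Hence
\[
g_{xy}(x)-g_{xy}(y)\ge\tau-3\delta(T+T')\ge(1/k-3\delta)\Delta .
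\]
Apply Lemma~\ref{lem:compress} with $\cG=\{g_{xy}:x\ne y\in Y\}$. All members of $\cG$ are 1-Lipschitz, so the resulting map satisfies
\[
(1/k-4\delta)\cdot d(x,y)\le\|\Phi(x)-\Phi(y)\|\le(1+\delta)\cdot d(x,y)\qquad\text{for all }x,y\in Y.
\]
By \eqref{eq:delta}, its distortion is at most $k+\eps$.

\paragraph{Bounding the dimension.}
By Lemma~\ref{lem:compress} and Claim~\ref{claim:family}, the dimension is
\[
O(bp\,\delta^{-2}\log n)=O\big(k^7\eps^{-3}\log(k/\eps)\cdot n^{1/k}\log^2n\big).
\]
This completes the proof of our main theorem.

\begin{theorem}\label{thm:pieces}
Let $k\ge1$ be an integer and $0<\eps\le1/2$. Every $n$-point metric can be partitioned into $(k/\eps)^{O(k)}$ pieces, each of which embeds with distortion $k+\eps$ into a normed space of dimension $(k/\eps)^{O(1)}\cdot n^{1/k}\log^2n$. If the metric is homogeneous, then one piece suffices.
\end{theorem}

\section{Embedding of Arbitrary Metrics in One Piece}

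Given a nonempty set $A\subseteq X$, the {\em cluster} of a point $z$ is $C(z)=\{x\in X:d(x,z)<d(x,A)\}$. The following claim is due to Thorup and Zwick \cite{TZ01}. We include the short proof.

\begin{claim}\label{claim:centers}
For every $1\le L\le n$ there is a nonempty set $A$ of size $O((n/L)\log n)$, for which every cluster has at most $2L$ points.
\end{claim}
\begin{proof}
Start with a single point in $A$, and note that adding points can only shrink the clusters. Let $W$ be the set of points whose cluster is larger than $2L$. If $W\ne\emptyset$, add to $A$ a sample of $\sigma=\lceil n/L\rceil$ independent uniform points of $W$.

Fix $x\in X$, and order $W$ by distance from $x$. The $j$-th point of $W$ keeps $x$ in its cluster only if none of the first $j$ points is sampled. So the expected number of points of $W$ that keep $x$ is at most $\sum_{j=1}^{|W|}(1-j/|W|)^\sigma\le|W|/\sigma$. Hence for some sample we have $\sum_{z\in W}|C(z)|\le n|W|/\sigma\le L|W|$, and at most half of the points of $W$ still have large clusters. After $O(\log n)$ such rounds $W$ is empty.
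\end{proof}

Let $k\ge2$ be an integer and $0<\eps\le1/2$. Set $K=2k-2$ and $\delta=\eps/(10K^2)$, and let $A$ be given by Claim~\ref{claim:centers} with $L=n^{1/k}$. For a pair $x\ne y$ write $\tau=d(x,y)/K$. Call the pair {\em remote} if both $d(x,A)$ and $d(y,A)$ are at least $\tau/2$.

\paragraph{Remote pairs.}
Let $\cF$ consist of the functions $f_{x,R}(z)=\varphi_R(d(z,x))$, for all $x\in X$ and all $R\in\cR$ with $R\le d(x,A)$. If $f_{x,R}(z)\ne0$ then $x\in C(z)$. So at most $4L$ centers $x$ contribute to the sum in \eqref{eq:energy}, and by Claim~\ref{claim:profile} that inequality holds on all of $X$ with $\Lambda=4Lp$.

For a remote pair let $R=\rd{\tau/2}$ and $g_{xy}=f_{x,R}-f_{y,R}$. Since $2R\le d(x,y)$, this function is 1-Lipschitz by Claim~\ref{claim:two}. By Claim~\ref{claim:profile},
\[
g_{xy}(x)-g_{xy}(y)=2\varphi_R(0)\ge(1-3\delta)\tau\ge(1/K-3\delta)\cdot d(x,y).
\]
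Lemma~\ref{lem:compress} now gives a $(1+\delta)$-Lipschitz map $\Phi_1$ on $X$, of dimension $O(p\,\delta^{-2}n^{1/k}\log n)$, such that $\|\Phi_1(x)-\Phi_1(y)\|\ge(1/K-4\delta)\cdot d(x,y)$ for every remote pair.

\paragraph{The remaining pairs.}
This step follows \cite{Mat96,EN19}. Let $Q=\max\{2,|A|^{1/(k-1)}\}=O(n^{1/k}\log n)$. For each $1\le i\le k-1$ draw $\lceil32Q\ln n\rceil$ independent sets $S\subseteq A$, each containing every point of $A$ independently with probability $Q^{-i}$. The map $\Phi_2$ has a coordinate $d(\cdot,S)$ for each nonempty set drawn. It is a 1-Lipschitz map into $\ell_\infty$, of dimension $O(kn^{1/k}\log^2n)$.

Consider a pair that is not remote, say with $d(x,A)<\tau/2$. For $0\le i\le k-1$ let $c_i=x$ if $i$ is even and $c_i=y$ if $i$ is odd, and let
\[
N_i=A\cap B^o\big(c_i,(i+\tfrac12)\tau\big).
\]
We have $|N_0|\ge1$ and $|N_{k-1}|\le Q^{k-1}$. Take the least $i\ge1$ with $|N_i|\le Q^i$. Then $|N_{i-1}|\ge Q^{i-1}$. The sets $N_{i-1}$ and $N_i$ are disjoint, because the radii of their open balls sum to $2i\tau\le d(x,y)$. So a set $S$ of density $Q^{-i}$ meets $N_{i-1}$ and avoids $N_i$ with probability at least
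\[
\big(1-e^{-1/Q}\big)\cdot\big(1-Q^{-i}\big)^{Q^i}\ge\frac1{2Q}\cdot\frac14 .
\]
When this happens, $d(c_i,S)-d(c_{i-1},S)\ge\tau$. The probability that it happens for none of the sets is at most $n^{-4}$. By the union bound we can fix the sets so that $\|\Phi_2(x)-\Phi_2(y)\|_\infty\ge d(x,y)/K$ for every pair that is not remote.

The final embedding is $\Phi_1\oplus\Phi_2$, where the norm is the maximum of the norms of the two components. It is $(1+\delta)$-Lipschitz, and it maps every pair to distance at least $(1/K-4\delta)\cdot d(x,y)$. With \eqref{eq:delta}, we obtain the following theorem.

\begin{theorem}\label{thm:whole}
Let $k\ge2$ be an integer and $0<\eps\le1/2$. Every $n$-point metric embeds with distortion $2k-2+\eps$ into a normed space of dimension $(k/\eps)^{O(1)}\cdot n^{1/k}\log^2n$.
\end{theorem}

\section{A Matching Lower Bound for All Norms}

\subsection{The Metric}

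We need two classical facts about the field $\F_q$, where $q$ is a power of 2. The first is the BCH bound.

\begin{claim}\label{claim:bch}
Suppose that a multiset of at most $2j$ nonzero elements of $\F_q$ has vanishing power sums of orders $1,3,\dots,2j-1$. Then every element appears in it an even number of times.
\end{claim}
\begin{proof}
In characteristic 2 the power sum of order $2i$ is the square of the one of order $i$, so the power sums of all orders $1,\dots,2j$ vanish. The same holds for the set of elements of odd multiplicity. If this set were nonempty, we would get a singular Vandermonde matrix on distinct nonzero elements.
\end{proof}

The second is the Weil--Carlitz--Uchiyama bound \cite{CU57}: every $\theta\in\F_q[s]$ of odd degree $e$ satisfies $|\sum_{s\in\F_q}(-1)^{{\rm Tr}\,\theta(s)}|\le(e-1)\sqrt q$, where ${\rm Tr}$ is the trace to $\F_2$. Every additive character of $\F_q^{k+1}$ has the form $v\mapsto(-1)^{{\rm Tr}(c\cdot v)}$. So every nontrivial character $\chi$ satisfies
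\begin{equation}\label{eq:weil}
\Big|\E_{s\in\F_q\setminus\{0\}}\ \chi(s,s^3,\dots,s^{2k+1})\Big|\le\frac{2k\sqrt q+1}{q-1}\le\frac{6k}{\sqrt q}.
\end{equation}

\paragraph{Construction.}
Fix an integer $k\ge1$ and $0<\alpha\le1$. Let $M$ and $q_0$ be the least powers of 2 with $M\ge4/\alpha$ and $q_0\ge288k^2/\alpha^2$, and let $q\ge q_0$ be any power of 2. Let $\pi:\F_q\to H$ be an additive homomorphism onto a group $H$ of order $M$. Consider the group
\[
\Gamma=\F_q^k\times H\times\F_{q_0}^{k+1},
\]
in which we identify $H$ with $\{0\}\times H\times\{0\}$. Its generators are
\[
\omega(s,t)=\big(s,s^3,\dots,s^{2k-1};\ \pi(s^{2k+1});\ t,t^3,\dots,t^{2k+1}\big),\qquad s\in\F_q\setminus\{0\},\quad t\in\F_{q_0}\setminus\{0\}.
\]
Let $d(x,y)$ be the minimum of $2k+2$ and the distance between $x$ and $y$ in the resulting Cayley graph. This metric is translation invariant, and therefore homogeneous.

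\begin{claim}\label{claim:far}
For all $x\in\Gamma$ and $h\in H\setminus\{0\}$ we have $d(x,x+h)=2k+2$.
\end{claim}
\begin{proof}
Suppose that $h\in H$ is a sum of at most $2k+1$ generators. Apply Claim~\ref{claim:bch} with $j=k+1$ to the last block of coordinates. Every $t$ appears an even number of times, so the number of summands is even, and hence at most $2k$. Now apply the claim with $j=k$ to the first block. Every $s$ appears an even number of times, so the middle coordinate of the sum is zero. Thus $h=0$.
\end{proof}

For a function $G$ from $\Gamma$ to a real vector space, let $PG(x)=\E_{s,t}\,G(x+\omega(s,t))$. In what follows $x\in\Gamma$ and $h\in H$ are uniform and independent, and $|\cdot|$ denotes a Euclidean norm.

\begin{claim}\label{claim:spectral}
Every function $G$ from $\Gamma$ to a Euclidean space satisfies
\[
\E|PG(x)-\E G|^2\le\frac{\alpha^2}8\cdot\E|G|^2\qquad\text{and}\qquad\E|PG(x)-PG(x+h)|^2\le\frac{72k^2}q\cdot\E|G|^2 .
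\]
\end{claim}
\begin{proof}
Each character $\chi$ of $\Gamma$ is an eigenfunction of $P$, with eigenvalue $\lambda_\chi=\E_{s,t}\,\chi(\omega(s,t))$. Using $\pi$, pull $\chi$ back to a product of a character of $\F_q^{k+1}$ and a character of $\F_{q_0}^{k+1}$. Then $\lambda_\chi$ is the product of two averages of the form in \eqref{eq:weil}. If $\chi$ is nontrivial, so is one of the two characters, and $\lambda_\chi^2\le36k^2/q_0\le\alpha^2/8$. If $\chi$ is nontrivial on $H$, then the first character is nontrivial, and $\lambda_\chi^2\le36k^2/q$.

Both inequalities now follow from Parseval's identity. For the second, note that $\E_h(1-\chi(h))^2$ is 0 if $\chi$ is trivial on $H$, and is 2 otherwise.
\end{proof}

\subsection{Bounding the Dimension}

\begin{theorem}\label{thm:lower}
Let $k\ge1$ be an integer and $0<\alpha,\eps\le1$. For every sufficiently large $n$ there is an $n$-point metric, in which every subset $Y$ of at least $\alpha n$ points has
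\[
\dim_{k+1-\eps}(Y)=\Omega\big(\alpha^9\eps^2k^{-10}\cdot n^{1/k}\big).
\]
For infinitely many $n$, the metric can be taken to be a translation invariant metric on an abelian group.
\end{theorem}
\begin{proof}
We first treat $(\Gamma,d)$. Let $Y\subseteq\Gamma$ have density $\beta\ge\alpha$, and let $\Phi$ be an embedding of $Y$ with distortion $k+1-\eps$ into an $m$-dimensional normed space, scaled to have Lipschitz constant 1. Translate $\Phi$ so that it vanishes at some point of $Y$. Then $\|\Phi(x)\|\le2k+2\le4k$ on $Y$. Extend $\Phi$ by zero to the rest of $\Gamma$. By John's theorem \cite{Joh48}, there is a Euclidean norm with $|v|\le\|v\|\le\sqrt m\,|v|$ for all $v$.

\paragraph{Many far pairs.}
Let $\psi=P\mathbf 1_Y$ and $Y'=\{x\in Y:\psi(x)\ge\alpha/2\}$. By Claim~\ref{claim:spectral} and Chebyshev's inequality,
\[
\Pr[\psi(x)<\beta/2]\le\frac{\alpha^2\beta/8}{\beta^2/4}\le\frac\alpha2 .
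\]
So $Y'$ has density $\beta'\ge\alpha/2$. Call $(x,h)$ {\em good} if $h\ne0$ and both $x$ and $x+h$ lie in $Y'$. By the Cauchy--Schwarz inequality over the cosets of $H$, we have $\Pr[x,x+h\in Y']\ge\beta'^2$. The case $h=0$ contributes $\beta'/M\le\beta'^2/2$ to this probability. Hence $(x,h)$ is good with probability at least $\alpha^2/8$. In particular $|Y|\ge2$, and $m\ge1$.

\paragraph{Separated barycenters.}
For $x\in Y'$ let $c(x)=P\Phi(x)/\psi(x)$. This is a convex combination of the images of the neighbors of $x$ that lie in $Y$. Therefore $\|c(x)-\Phi(x)\|\le1$ and $\|c(x)\|\le4k$. Let $(x,h)$ be good, and put $y=x+h$. By Claim~\ref{claim:far},
\[
\|c(x)-c(y)\|\ge\|\Phi(x)-\Phi(y)\|-2\ge\frac{2k+2}{k+1-\eps}-2\ge\frac\eps k .
\]
Since $\psi(x)\big(c(x)-c(y)\big)=P\Phi(x)-P\Phi(y)+\big(\psi(y)-\psi(x)\big)c(y)$, it follows that
\[
\frac{\alpha\eps}{2k}\le\sqrt m\cdot|P\Phi(x)-P\Phi(y)|+4k\cdot|\psi(x)-\psi(y)| .
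\]
Square this inequality and take expectations. Applying Claim~\ref{claim:spectral} to $\Phi$ and to $\mathbf 1_Y$, we get
\[
\frac{\alpha^2}8\cdot\frac{\alpha^2\eps^2}{4k^2}\le2(m+1)\cdot16k^2\cdot\frac{72k^2}q .
\]
Thus $m=\Omega(\alpha^4\eps^2k^{-6}q)$. As $|\Gamma|=q^kMq_0^{k+1}$, we have $q\ge|\Gamma|^{1/k}/(Mq_0^2)=\Omega(\alpha^5k^{-4}|\Gamma|^{1/k})$. This proves the theorem when $n=|\Gamma|$.

\paragraph{Other values of $n$.}
Build $\Gamma$ with $\alpha/2$ in place of $\alpha$, taking the largest $q$ for which $|\Gamma|\le n$. Then $|\Gamma|^{1/k}\ge n^{1/k}/2$. Replace each point by $\lfloor n/|\Gamma|\rfloor$ or $\lceil n/|\Gamma|\rceil$ copies, so that there are $n$ points in total. Copies of the same point are at distance 1, and all other distances are inherited. Any $\alpha n$ of the new points include copies of at least $\alpha|\Gamma|/2$ distinct points of $\Gamma$, so the bound follows from the previous case.
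\end{proof}

Finally, we combine Theorem~\ref{thm:lower} with Theorem~\ref{thm:pieces} for $k=\lfloor D\rfloor$, and with Theorem~\ref{thm:whole} for $k=2$.

\begin{corollary}
Fix a non-integer $D>1$, and let $C$ be a sufficiently large constant depending only on $D$. For large $n$, each of the following quantities is $\Omega_D(n^{1/\lfloor D\rfloor})$ and $O_D(n^{1/\lfloor D\rfloor}\log^2n)$.
\begin{enumerate}
\item The least $m$ such that every $n$-point metric can be partitioned into at most $C$ pieces $Y$ with $\dim_D(Y)\le m$.
\item The least $m$ such that every $n$-point metric has a subset $Y$ with $|Y|\ge n/C$ and $\dim_D(Y)\le m$.
\item The maximum of $\dim_D(X)$ over homogeneous metrics $X$ with at most $n$ points.
\item The quantity $\dim_D(n)$ itself, provided that $2<D<3$.
\end{enumerate}
\end{corollary}

\begin{thebibliography}{ALSV13}

\bibitem[Alo94]{Alo94}
N.~Alon. Explicit Ramsey graphs and orthonormal labelings. {\em Electron. J. Combin.}, 1:R12, 1994.

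\bibitem[ALSV13]{ALSV13}
N.~Alon, T.~Lee, A.~Shraibman, and S.~Vempala. The approximate rank of a matrix and its algorithmic applications. In {\em STOC}, 2013.

\bibitem[AR92]{AR92}
J.~Arias-de-Reyna and L.~Rodr\'iguez-Piazza. Finite metric spaces needing high dimension for Lipschitz embeddings in Banach spaces. {\em Israel J. Math.}, 79, 1992.

\bibitem[AT25]{AT25}
D.~J. Altschuler and K.~Tikhomirov. Metric dimension reduction modulus for superlogarithmic distortion. arXiv:2507.02785, 2025.

\bibitem[Bou85]{Bou85}
J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. {\em Israel J. Math.}, 52, 1985.

\bibitem[CU57]{CU57}
L.~Carlitz and S.~Uchiyama. Bounds for exponential sums. {\em Duke Math. J.}, 24, 1957.

\bibitem[EN19]{EN19}
M.~Elkin and O.~Neiman. Lossless prioritized embeddings. arXiv:1907.06983, 2019.

\bibitem[JL84]{JL84}
W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp. Math.}, 26, 1984.

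\bibitem[JLS87]{JLS87}
W.~B. Johnson, J.~Lindenstrauss, and G.~Schechtman. On Lipschitz embedding of finite metric spaces in low dimensional normed spaces. In {\em Geometrical Aspects of Functional Analysis}, Lecture Notes in Math. 1267, 1987.

\bibitem[Joh48]{Joh48}
F.~John. Extremum problems with inequalities as subsidiary conditions. In {\em Studies and Essays Presented to R.~Courant on his 60th Birthday}, 1948.

\bibitem[LLR95]{LLR95}
N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. {\em Combinatorica}, 15, 1995.

\bibitem[Mat92]{Mat92}
J.~Matou\v{s}ek. Note on bi-Lipschitz embeddings into normed spaces. {\em Comment. Math. Univ. Carolin.}, 33, 1992.

\bibitem[Mat96]{Mat96}
J.~Matou\v{s}ek. On the distortion required for embedding finite metric spaces into normed spaces. {\em Israel J. Math.}, 93, 1996.

\bibitem[Nao17]{Nao17}
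A.~Naor. A spectral gap precludes low-dimensional embeddings. In {\em SoCG}, 2017. arXiv:1611.08861.

\bibitem[Nao18]{Nao18}
A.~Naor. Metric dimension reduction: a snapshot of the Ribe program. In {\em Proceedings of the ICM}, 2018. arXiv:1809.02376.

\bibitem[Nao21]{Nao21}
A.~Naor. An average John theorem. {\em Geom. Topol.}, 25, 2021. arXiv:1905.01280.

\bibitem[TZ01]{TZ01}
M.~Thorup and U.~Zwick. Compact routing schemes. In {\em SPAA}, 2001.

\bibitem[TZ05]{TZ05}
M.~Thorup and U.~Zwick. Approximate distance oracles. {\em J. ACM}, 52, 2005.

\end{thebibliography}

\end{document}
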